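\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\capn}{\operatorname{cap}_n}
\newcommand{\Ric}{\operatorname{Ric}}

\title[Riesz decomposition of $n$-superharmonic functions]{On the Riesz decomposition of $n$-superharmonic functions and some applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $n$-superharmonic function in $n$ dimensions is the sum of an explicit multiple of the Wolff potential of its Riesz measure and a continuous function. At a singular point we obtain an expansion in terms of the Riesz measure, with error $o(1)$ and with no exceptional set. It implies the Arsove--Huber type theorem of Ma and Qing and its recent refinement by Ma, and it identifies the radial profile that those theorems leave undetermined. As a geometric application, for complete conformal metrics on $\R^n$ with nonnegative Ricci curvature, we give a necessary and sufficient curvature condition for the distance function to grow like that of the model cone.
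\end{abstract}

\maketitle

\section{Introduction}

This paper is about the precise relation between an $n$-superharmonic function $w$ in $n\ge3$ dimensions and its Riesz measure
\[
\mu=-\Delta_nw=-\operatorname{div}(|\nabla w|^{n-2}\nabla w).
\]
In the plane, a superharmonic function is a logarithmic potential plus a harmonic function, and the study of singularities in \cite{Hay,AH} starts from that formula. In higher dimensions the usual substitute is the Wolff potential estimate of Kilpel\"ainen and Mal\'y \cite{KM94}, which determines $w$ only up to multiplicative constants.

Let us recall what is known when $w\ge0$ is $n$-superharmonic in $B(0,2)$. Ma and Qing \cite[Theorem 1.1]{MQ} proved that, for some $m\ge0$,
\begin{equation}\label{MQ}
w(x)=(m+o(1))\log\frac1{|x|}\quad\text{as $x\to0$ outside an $n$-thin set,}
\end{equation}
and that $w\ge m\log\frac1{|x|}-C$. Liu, Ma, Qing and Zhong \cite{LMQZ} showed that $|\Sp|m^{n-1}=\mu(\{0\})$, that $n$-thin sets are exactly the exceptional sets for \eqref{MQ}, and that there is a version for the $p$-Laplacian. The strongest result we know of is due to Ma \cite{Ma}:
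\begin{equation}\label{Ma}
w(x)=\underline w(|x|)+o(1)\quad\text{as $x\to0$ outside a weakly $n$-thin set,}
\end{equation}
where $\underline w(r)=\inf_{|x|=r}w$. The two kinds of thinness are recalled in Section \ref{Sub:potential}. Formula \eqref{Ma} compares $w$ with its own minimum. It does not say what $\underline w$ is, and in terms of $\mu$ the error in \eqref{MQ} remains $o(\log\frac1{|x|})$.

Our first goal is to reduce that error to $o(1)$. Throughout we write $\sigma=|\Sp|$ and
\begin{equation}\label{def}
a(x,s)=\Big(\frac{\mu(B(x,s))}{\sigma}\Big)^{\frac1{n-1}},\qquad \W(x,R)=\int_0^Ra(x,s)\frac{ds}s .
\end{equation}
Thus $\W$ is the Wolff potential $W^\mu_{1,n}$ multiplied by $\sigma^{-1/(n-1)}$.

\begin{theorem}\label{T1}
Let $w$ be $n$-superharmonic in $B(0,2)\subset\R^n$ with Riesz measure $\mu$, and put
\[
V(r)=\int_r^1\Big(\frac{\mu(B(0,s))}{\sigma}\Big)^{\frac1{n-1}}\frac{ds}s .
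\]
There is a constant $c\in\R$ such that, as $x\to0$ without restriction,
\begin{equation}\label{expansion}
w(x)=V(|x|)+c+\W\big(x,\tfrac12|x|\big)+o(1).
\end{equation}
Moreover,
\begin{itemize}
\item $w(x)=V(|x|)+c+o(1)$ outside a weakly $n$-thin set;
\item $w(x)=V(|x|)+o(\log\frac1{|x|})$ outside an $n$-thin set;
\item $\underline w(r)=V(r)+c+o(1)$ as $r\to0$;
\item $\int_{B(0,1)}\big|\nabla\big(w(x)-V(|x|)\big)\big|\,|x|^{1-n}dx<\infty$.
\end{itemize}
\end{theorem}

As $s\to0$, $a(0,s)$ decreases to $m=(\mu(\{0\})/\sigma)^{1/(n-1)}$. So Theorem \ref{T1} contains \eqref{MQ}, the accompanying lower bound, and \eqref{Ma}. None of these is used in its proof. When $m=0$ and $w(0)=\infty$ it gives the exact rate of blow-up. When $m>0$ it gives the following alternative, in which a linear potential of $\mu$ appears. The case where $\mu$ is a point mass goes back to Kichenassamy and V\'eron \cite{KV}.

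\begin{corollary}\label{C1}
In Theorem \ref{T1} suppose that $m>0$. If
\begin{equation}\label{moment}
\int_{0<|y|<1}\log\frac1{|y|}\,d\mu(y)<\infty,
\end{equation}
then $w(x)-m\log\frac1{|x|}$ has a finite limit as $x\to0$ outside a weakly $n$-thin set. Otherwise it tends to $+\infty$ as $x\to0$, and outside a weakly $n$-thin set
\[
w(x)-m\log\frac1{|x|}=\frac{1+o(1)}{(n-1)\sigma m^{n-2}}\int_{0<|y|<1}\log\frac1{\max\{|x|,|y|\}}\,d\mu(y).
\]
\end{corollary}

Our second goal, reached by the same argument, is a Riesz decomposition for the $n$-Laplacian. For an open set $\Omega$ let $\Omega^R=\{x:\overline{B(x,R)}\subset\Omega\}$.

\begin{theorem}\label{T2}
Let $w$ be $n$-superharmonic in $\Omega\subset\R^n$ and let $R>0$. There is a continuous function $h_R:\Omega^R\to\R$ such that
\begin{equation}\label{riesz}
w(x)=\W(x,R)+h_R(x)\quad\text{for every }x\in\Omega^R.
\end{equation}
If $w\ge0$ in $B(x,4R)\subset\Omega$, then
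\begin{equation}\label{hbound}
|h_R(x)|\le C(n)\inf_{B(x,R)}w .
\end{equation}
\end{theorem}

In particular, up to a multiple of the infimum, the upper and lower estimates of \cite{KM94} hold with one and the same constant in front of the Wolff potential. This is special to the conformally invariant exponent. No decomposition like \eqref{riesz} holds for the $p$-Laplacian with $1<p<n$ and $p\ne2$ (Remark \ref{R:p}).

The proof has four steps. In the first we regard a punctured ball as a half cylinder and prove a decay inequality for the non-radial part of the field $|\nabla w|^{n-2}\nabla w$. The inequality is linear in $\mu$, and it is uniform between the degenerate and non-degenerate regimes. In the second step we deduce that the non-radial part of $\nabla w$ on an annulus is controlled by the \emph{increments} of $a(x,\cdot)$ at nearby scales. Since $a(x,\cdot)$ is monotone, these errors have a finite sum over all scales, even if $\W(x,R)=\infty$. The third step produces $h_R$ and its bound. The last step gives \eqref{expansion} and the continuity of $h_R$.

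Several ingredients of the first step are borrowed. Bounded test functions for measure data come from \cite{BG,KM94}, and energy decay along a cylinder is the Saint-Venant principle (cf.\ \cite{Tou}). The functions $\Phi_b$ below are of the shifted type used in \cite{DE}. The idea that estimates become linear when written for $|\nabla w|^{p-2}\nabla w$ is that of Kuusi and Mingione \cite{KuMi}. Our treatment of thin sets follows \cite{MQ}.

For an application, let $g=e^{2\phi}|dx|^2$ be a smooth, complete, non-flat metric on $\R^n$ with $\Ric_g\ge0$. The function $\phi$ is $n$-superharmonic with Riesz measure
\begin{equation}\label{ricci}
d\mu=\Ric_g(\nabla^g\phi)\,|\nabla\phi|^{n-2}e^{2\phi}\,dx,
\end{equation}
where $\Ric_g(\nabla^g\phi)$ is the Ricci curvature in the direction of $\nabla^g\phi$. By \cite[Theorem 1.3]{MQ} there is $m\in(0,1]$ such that
\begin{equation}\label{MQg}
\mu(\R^n)=\sigma m^{n-1}\quad\text{and}\quad\phi(x)\ge-m\log|x|-C\ \text{ for }|x|\ge1.
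\end{equation}
The question of whether $d_g(0,x)$ is comparable to $|x|^{1-m}$ comes up in \cite[Section 5]{MQ}. Cai and Lai \cite{CL} proved that $\log d_g(0,x)/\log|x|\to1-m$ when $m<1$. As they explain, this also follows from Ma's comparison in \cite{Ma} between the balls of $g$ and those of $e^{2\underline\phi}|dx|^2$. We answer the question in terms of curvature.

\begin{theorem}\label{T3}
Let $g$, $\mu$ and $m$ be as above. There is a constant $c$ such that, with $U(r)=c-\int_1^ra(0,s)\frac{ds}s$,
\begin{equation}\label{geo}
\phi(x)=U(|x|)+\W\big(x,\tfrac12|x|\big)+o(1),\qquad d_g(0,x)=(1+o(1))\int_1^{|x|}e^{U(r)}dr
\end{equation}
as $x\to\infty$. The quotient $d_g(0,x)/|x|^{1-m}$, or $d_g(0,x)/\log|x|$ if $m=1$, has a limit in $(0,\infty]$. This limit is finite if and only if
\begin{equation}\label{geomoment}
\int_{|x|>1}\log|x|\ \Ric_g(\nabla^g\phi)\,|\nabla\phi|^{n-2}e^{2\phi}\,dx<\infty .
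\end{equation}
Both cases occur for every $m\in(0,1]$.
\end{theorem}

Section \ref{S2} collects the known results we use and sets up the notation. Theorem \ref{T2} is proved in Section \ref{S3}. Section \ref{S4} contains the proofs of Theorem \ref{T1} and Corollary \ref{C1}, and a version at infinity. Theorem \ref{T3} is proved in Section \ref{S5}.

\section{Preliminaries and background}\label{S2}

Balls are open. In Sections \ref{S2} and \ref{S3}, $C$ denotes a positive constant that depends only on $n$.

\subsection{Basic properties of $n$-superharmonic functions}

A lower semicontinuous function $w:\Omega\to(-\infty,\infty]$, not identically infinite in any component, is \emph{$n$-superharmonic} if the following holds for each open $G\Subset\Omega$: a function in $C(\overline G)$ that is $n$-harmonic in $G$ and lies below $w$ on $\partial G$ lies below $w$ in $G$. Write $A(\xi)=|\xi|^{n-2}\xi$. The following facts are standard. See \cite[Chapters 3 and 7]{HKM}, \cite[Theorems 5.11 and 5.15]{Lind} and \cite[Theorem 2.1]{KM92}.

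\begin{lemma}\label{L:facts}
Let $w$ be $n$-superharmonic in $\Omega$ and let $B(x,2r)\subset\Omega$.
\begin{enumerate}
\item Each truncation $\min\{w,T\}$ is $n$-superharmonic and is a weak supersolution in $W^{1,n}_{loc}$. Also $w\in W^{1,q}_{loc}$ for $1\le q<n$, and there is a Radon measure $\mu\ge0$ with $\int A(\nabla w)\cdot\nabla\psi\,dy=\int\psi\,d\mu$ for all $\psi\in C_c^\infty(\Omega)$.
\item If $w\ge0$ in $B(x,2r)$, then
\[
\fint_{B(x,r)}w\,dy+\Big(\frac1r\int_{B(x,r)}|\nabla w|^{n-1}dy\Big)^{\frac1{n-1}}\le C\inf_{B(x,r)}w .
\]
\item For every $\ell\in\R$, \ $\sup_{B(x,r)}(\ell-w)_+\le C\fint_{B(x,2r)}(\ell-w)_+\,dy$.
\end{enumerate}
\end{lemma}

We record two consequences.

\begin{lemma}\label{L:growth}
Let $w\ge0$ be $n$-superharmonic in $B(x,4R)$ and let $M=\inf_{B(x,R)}w$. Then $a(x,R)\le CM$, and $\inf_{B(x,r)}w\le CM\log(4R/r)$ for $0<r\le R$.
\end{lemma}

\begin{proof}
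For the first bound, test the equation with a cut-off function supported in $B(x,2R)$ and use Lemma \ref{L:facts}(2). For the second, let $i=\inf_{B(x,r)}w$. By comparison,
\[
w(y)\ge i\,\frac{\log(2R/|y-x|)}{\log(4R/r)}\quad\text{for }\frac r2<|y-x|<2R.
\]
Hence $M\ge i\log2/\log(4R/r)$.
\end{proof}

\subsection{The situation in the plane}

For $n=2$, Fubini's theorem gives
\[
\W(x,R)=\frac1{2\pi}\int\log^+\frac R{|x-y|}\,d\mu(y).
\]
In that case Theorem \ref{T2} is Jensen's formula, and $h_R(x)$ is the mean of $w$ over $\partial B(x,R)$. The reason is that the flux of $\nabla w$ through a circle is, up to normalization, the derivative of the circular mean of $w$. For $n\ge3$ the measure prescribes the flux of $A(\nabla w)$ instead. This says something precise about the mean of $w$ only if $\nabla w$ is nearly radial, and Section \ref{S3} measures how nearly radial it is.

\subsection{Capacity, thinness and the Wolff potential}\label{Sub:potential}

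For compact $K\subset\Omega$, $\capn(K,\Omega)$ is the infimum of $\int|\nabla\psi|^n$ over $\psi\in C_c^\infty(\Omega)$ with $\psi\ge1$ on $K$. It is extended to open sets from inside and then to all sets from outside. Put
\[
\omega_i=\{2^{-i-1}\le|x|\le2^{-i}\},\qquad\Omega_i=\{2^{-i-2}<|x|<2^{-i+1}\},
\]
and consider the condition
\begin{equation}\label{thin}
\sum_{i\ge1}i^{q(n-1)}\capn(E\cap\omega_i,\Omega_i)<\infty .
\end{equation}
A set $E$ is \emph{$n$-thin} at $0$ if \eqref{thin} holds with $q=1$ \cite{MQ}, and \emph{weakly $n$-thin} if it holds with $q=0$ \cite{Ma}. The next lemma combines \cite[Theorem 2.4]{KM92} with \cite[Theorem 1.6 and Lemma 3.9]{KM94}, as in \cite[Section 3.1]{MQ}. We need it only for the statements about thin sets.

\begin{lemma}\label{L:KM}
Let $\mu\ge0$ be a finite Radon measure on a bounded domain $G$. There is an $n$-superharmonic function $u\ge0$ in $G$ with $-\Delta_nu=\mu$ such that $\capn(\{u>\lambda\},G)\le\lambda^{1-n}\mu(G)$ for all $\lambda>0$, and $\W(x,r)\le Cu(x)$ whenever $B(x,3r)\subset G$.
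\end{lemma}

\subsection{The $n$-Laplace equation on the cylinder}\label{Sub:cyl}

Let $w$ be $n$-superharmonic near $\overline{B(x,R)}$. Write $y=x+Re^{-t}\theta$ with $t>0$ and $\theta\in\Sp$. Let $D$ be the gradient of the product metric in $(t,\theta)$, and set
\[
dv=\frac{dt\,d\theta}\sigma=\frac{dy}{\sigma|y-x|^n},\qquad\nu=\frac\mu\sigma,\qquad Q_k=(k,k+1]\times\Sp .
\]
On $Q_k$, $dv$ is a probability measure comparable to normalized Lebesgue measure. We have $|Dw|=|y-x||\nabla w|$, and the equation becomes
\begin{equation}\label{cyl}
\int A(Dw)\cdot D\psi\,dv=\int\psi\,d\nu .
\end{equation}
The function $b(t)=a(x,Re^{-t})$ is nonnegative and nonincreasing. In \eqref{cyl} take $\psi=\int_0^t\chi$ with $\chi\in C_c^\infty(0,\infty)$, which is a smooth function of $y$ that is constant near $x$. This gives the flux identity
\begin{equation}\label{flux}
\fint_{\Sp}A(Dw)\cdot\partial_t\,d\theta=b(t)^{n-1}\quad\text{for a.e. }t .
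\end{equation}
We put
\[
b_k=b(k),\qquad\delta_k=b_k-b_{k+1},\qquad\nu_k=\nu(Q_k)=b_k^{n-1}-b_{k+1}^{n-1},
\]
and measure the failure of radial symmetry in two ways:
\[
\E_k=\int_{Q_k}\big|A(Dw)-b(t)^{n-1}\partial_t\big|\,dv,\qquad\varepsilon_k=\int_{Q_k}\big|Dw-b(t)\partial_t\big|\,dv .
\]

For $b\ge0$ let $\Phi_b(s)=b^{n-2}s+s^{n-1}$, $s\ge0$. Recall the standard inequalities
\begin{gather*}
|A(\xi)-A(\xi')|\le C(|\xi|+|\xi'|)^{n-2}|\xi-\xi'|,\\
(A(\xi)-A(\xi'))\cdot(\xi-\xi')\ge C^{-1}(|\xi|+|\xi'|)^{n-2}|\xi-\xi'|^2.
\end{gather*}
They show that $Y=A(b\partial_t+\xi)-b^{n-1}\partial_t$ satisfies
\begin{equation}\label{mono}
C^{-1}\Phi_b(|\xi|)\le|Y|\le C\Phi_b(|\xi|),\qquad Y\cdot\xi\ge C^{-1}|\xi|\Phi_b(|\xi|).
\end{equation}
The function $\Phi_b$ is convex and increasing, and
\begin{gather}
\kappa\Phi_b(s)\le\Phi_b(\kappa s)\le\kappa^{n-1}\Phi_b(s)\quad\text{for }\kappa\ge1,\label{hom}\\
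\Phi_b(s)\le\tau^{-1}s\,\Phi_b(s)+\Phi_b(\tau)\quad\text{for }\tau>0.\label{young}
\end{gather}
None of the constants depends on $b$.

\section{Higher dimensional Riesz decomposition}\label{S3}

In the first two steps $w\ge0$ is $n$-superharmonic in $B(x,4R)$, $M=\inf_{B(x,R)}w$, and the notation is that of Section \ref{Sub:cyl}.

\subsection{The first step: a linear estimate for the flux}

\begin{lemma}\label{L:window}
There is an integer $L=L(n)\ge4$ such that, for all $k\ge L+1$,
\begin{equation}\label{window}
\E_k\le\frac12\max_{|j-k|\le L}\E_j+C\sum_{|j-k|\le L+1}\nu_j .
\end{equation}
\end{lemma}

\begin{proof}
Translate $t$ so that the given index is $0$. Put $Z=[-L,L+1]\times\Sp$ and $N=\nu(Z)$. It suffices to show that for every $L\ge4$
\begin{equation}\label{window2}
\E_0\le CL^{-1/2}\max_{|j|\le L}\E_j+CL^{3/2}N,
\end{equation}
with $C$ independent of $L$.

We may assume that $w\in W^{1,n}_{loc}$. Indeed, $A(\nabla\min\{w,T\})\to A(\nabla w)$ in $L^1_{loc}$ as $T\to\infty$. By \eqref{flux}, the numbers $\E_j$ of the truncations converge to those of $w$. Their Riesz measures converge weakly, so the upper limit of their normalized masses on the compact set $Z$ is at most $N$.

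\medskip
\noindent\emph{Normalization.} Let $b=b_0$, $\Phi=\Phi_b$, $u=w-bt$, $Y=A(Dw)-b^{n-1}\partial_t$ and $Y_t=Y\cdot\partial_t$. On $Z$ we have $|b(t)^{n-1}-b^{n-1}|\le N$. So \eqref{flux}, \eqref{cyl} and mollification give
\begin{equation}\label{Y}
\Big|\fint_{\Sp}Y_t\,d\theta\Big|\le N,\qquad\Big|\int Y\cdot D\psi\,dv\Big|\le N\|\psi\|_\infty
\end{equation}
for a.e.\ $t\in[-L,L+1]$ and all bounded $\psi\in W^{1,n}$ compactly supported in the interior of $Z$. For $|j|\le L$ define
\[
f_j=\int_{Q_j}\Phi(|Du|)\,dv,\qquad s_j=\Phi^{-1}(f_j),\qquad G_j=s_jf_j,
\]
and let $f=N+\max_{|j|\le L}f_j$. By \eqref{mono}, $\E_j\le Cf_j+N$ and $f_j\le C(\E_j+N)$. Hence \eqref{window2} will follow from
\begin{equation}\label{goal}
f_0^2\le C\big(L^{-1}f^2+LNf\big).
\end{equation}
We may assume $f>0$. Let $\rho\in(0,1)$ be a small number, to be fixed in terms of $n$. Until it is fixed, constants do not depend on it. Set $\Lambda=\rho^{1-n}f$ and $\lambda=\Phi^{-1}(\Lambda)$. By \eqref{hom},
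\begin{equation}\label{small}
f_j\le\rho^{n-1}\Lambda,\qquad s_j\le\rho\lambda,\qquad G_j\le\lambda\Lambda,\qquad f_j^2\le\frac\Lambda\lambda G_j .
\end{equation}
From now on $-L\le j\le L-1$. A star denotes the sum of two consecutive terms, as in $f_j^*=f_j+f_{j+1}$. Since $\Phi$ is increasing, $s_j^*f_j^*\le2G_j^*$.

\medskip
\noindent\emph{The set where $u$ is far from its mean.} For $|t|\le L$ let $\bar u(t)=\int_{(t,t+1)\times\Sp}u\,dv$. By Jensen's inequality,
\begin{equation}\label{ubar}
|\bar u'|\le\int_{Q_j\cup Q_{j+1}}|Du|\,dv\le s_j^*\le2\rho\lambda\quad\text{on }Q_j .
\end{equation}
On $Q_j$, $\bar u$ differs from the mean of $u$ over $Q_j\cup Q_{j+1}$ by at most $C\|Du\|_{L^1(Q_j\cup Q_{j+1})}$. So the Sobolev--Poincar\'e inequality gives
\[
\|u-\bar u\|_{L^{\frac n{n-1}}(Q_j)}\le C\|Du\|_{L^1(Q_j\cup Q_{j+1})},\qquad\|u-\bar u\|_{L^n(Q_j)}\le C\|Du\|_{L^{n-1}(Q_j\cup Q_{j+1})}.
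\]
Applying these to the two terms of $\Phi$, we get
\begin{equation}\label{sob}
\big\|\Phi(|u-\bar u|)\big\|_{L^{\frac n{n-1}}(Q_j)}\le Cf_j^* .
\end{equation}
Put
\[
z=\frac{u-\bar u}\lambda,\qquad\gamma=\frac1{(n-1)^2},\qquad H=\max\{1,|z|\}^{1+\gamma},\qquad P_j=Q_j\cap\{|z|>1\}.
\]
On $P_j$, \eqref{hom} gives $\Phi(\lambda H)\le|z|^{\frac1{n-1}}\Phi(\lambda|z|)$ and $|z|\le\Phi(\lambda|z|)/\Lambda$. By \eqref{sob} and \eqref{small},
\begin{equation}\label{tail}
\int_{P_j}\Phi(\lambda H)\,dv\le C\Lambda^{-\frac1{n-1}}(f_j^*)^{\frac n{n-1}}\le C\rho f_j^* .
\end{equation}

\medskip
\noindent\emph{A lower bound for a weighted energy.} Let $\zeta(t)=(1-2|t|/L)_+$ and $\zeta_j=\inf_{Q_j}\zeta$, and define the finite quantities
\[
I=\int\zeta^2H^{-1}|Du|\Phi(|Du|)\,dv,\qquad S=\sum_j\zeta_j^2G_j .
\]
We have $\zeta\le\zeta_j+2/L$ on $Q_j$, $|\zeta_{j+1}-\zeta_j|\le2/L$ and $\zeta_L=0$. Since there are $2L$ indices and $G_j\le\lambda\Lambda$,
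\begin{equation}\label{shift}
\sum_j\Big(\zeta_j+\frac2L\Big)^2G_j^*\le CS+C\frac{\lambda\Lambda}L .
\end{equation}
If $s_j>0$, use \eqref{young} on $Q_j$ with $s=|Du|$ and $\tau=s_jH/2$. Outside $P_j$ we have $\Phi(\tau)\le f_j/2$, and on $P_j$ we have $\Phi(\tau)\le\Phi(\lambda H)$. By \eqref{tail},
\[
f_j\le\frac2{s_j}\int_{Q_j}H^{-1}|Du|\Phi(|Du|)\,dv+\frac{f_j}2+C\rho f_j^* .
\]
Multiply by $2\zeta_j^2s_j$, sum, and use \eqref{shift}. The result is
\begin{equation}\label{lower}
S\le4I+C\rho S+C\frac{\lambda\Lambda}L .
\end{equation}

\medskip
\noindent\emph{An upper bound for the weighted energy.} Let $\Psi(s)=\int_0^s\max\{1,|\tau|\}^{-1-\gamma}d\tau$. This function is $C^1$, it is bounded by $1+1/\gamma$, and $\Psi'(z)=H^{-1}$. So $\psi=\zeta^2\Psi(z)$ is admissible in \eqref{Y}. Expanding $D\psi$ and using \eqref{mono}, we find
\begin{align*}
C^{-1}I\le\int\zeta^2H^{-1}Y\cdot Du\,dv
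={}&\lambda\int Y\cdot D\psi\,dv+\int\zeta^2\bar u'\,Y_t\,dv\\
&-2\lambda\int\zeta\zeta'\Psi(z)Y_t\,dv+\int\zeta^2(H^{-1}-1)\bar u'\,Y_t\,dv .
\end{align*}
The function $\zeta^2\bar u'$ depends only on $t$. Hence, by \eqref{Y} and \eqref{ubar}, the first two terms on the right are together at most $CL\lambda N$. By the last inequality of \eqref{small} and the Cauchy--Schwarz inequality, the third term is at most
\[
\frac{C\lambda}L\sum_j\Big(\zeta_j+\frac2L\Big)f_j\le C\Big(S\,\frac{\lambda\Lambda}L\Big)^{1/2}+C\frac{\lambda\Lambda}L .
\]
The integrand of the fourth term vanishes outside the sets $P_j$. We use \eqref{young} with $\tau=\lambda H$, and then \eqref{ubar}, \eqref{tail} and \eqref{shift}. The fourth term is at most
\begin{align*}
C\sum_js_j^*\int_{P_j}\zeta^2\Phi(|Du|)\,dv
&\le C\rho I+C\rho\sum_j\Big(\zeta_j+\frac2L\Big)^2s_j^*f_j^*\\
&\le C\rho(I+S)+C\frac{\lambda\Lambda}L .
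\end{align*}
Together with \eqref{lower}, these estimates give
\[
I+S\le C\rho(I+S)+C\Big(S\,\frac{\lambda\Lambda}L\Big)^{1/2}+C\frac{\lambda\Lambda}L+CL\lambda N .
\]
Now fix $\rho$ so that $C\rho\le\frac12$. Absorbing the first two terms on the right, we obtain $S\le C\lambda(\Lambda/L+LN)$. Since $\zeta_0\ge\frac12$, \eqref{small} gives $f_0^2\le4S\Lambda/\lambda\le C(\Lambda^2/L+LN\Lambda)$. As $\Lambda=\rho^{1-n}f$, this is \eqref{goal}.
\end{proof}

\subsection{The second step: summing over all scales}

\begin{proposition}\label{P:sum}
There is $\alpha=\alpha(n)>0$ such that, for all $k\ge0$,
\begin{equation}\label{eps}
\varepsilon_k\le C\sum_{j\ge0}e^{-\alpha|j-k|}\delta_j+Ce^{-\alpha k}M .
\end{equation}
In particular $\sum_{k\ge0}\varepsilon_k\le CM$.
\end{proposition}

\begin{proof}
By \eqref{flux}, Lemma \ref{L:facts}(2) and Lemma \ref{L:growth},
\begin{equation}\label{poly}
\E_j\le2\int_{Q_j}|Dw|^{n-1}dv\le C(1+j)^{n-1}M^{n-1}.
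\end{equation}
Define $\beta>0$ by $e^{\beta L}=\frac32$. Fix $k$ and let $K=\sup_{j\ge0}e^{-\beta|j-k|}\E_j$, which is finite by \eqref{poly}. For $j\le L$ we have $e^{-\beta|j-k|}\E_j\le Ce^{-\beta k}M^{n-1}$. For $j\ge L+1$, Lemma \ref{L:window} gives
\[
e^{-\beta|j-k|}\E_j\le\frac34K+C\sum_{i\ge0}e^{-\beta|i-k|}\nu_i .
\]
Taking the supremum over $j$, we conclude that
\begin{equation}\label{linear}
\E_k\le K\le C\sum_{j\ge0}e^{-\beta|j-k|}\nu_j+Ce^{-\beta k}M^{n-1}.
\end{equation}

We now pass from the flux to the gradient. Let $\Phi=\Phi_{b_k}$, and let $d_j$ be the sum of the $\delta_i$ with $\min\{j,k\}\le i\le\max\{j,k\}$. Both $b_j$ and $b_{j+1}$ lie within $d_j$ of $b_k$, so $\nu_j\le C\Phi(d_j)$ by \eqref{mono}. Also $M^{n-1}\le\Phi(M)$. By Jensen's inequality, \eqref{mono} and \eqref{linear},
\[
\Phi\Big(\int_{Q_k}|Dw-b_k\partial_t|\,dv\Big)\le C(\E_k+\nu_k)\le C\sum_{j\ge0}e^{-\beta|j-k|}\Phi(d_j)+Ce^{-\beta k}\Phi(M).
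\]
The function $\Phi^{-1}$ is concave and vanishes at $0$, so it is subadditive. By \eqref{hom}, $\Phi^{-1}(\kappa s)\le\max\{\kappa,\kappa^{1/(n-1)}\}\Phi^{-1}(s)$ for all $\kappa>0$. With $\alpha=\beta/(n-1)$ we get
\[
\varepsilon_k\le\delta_k+C\sum_{j\ge0}e^{-\alpha|j-k|}d_j+Ce^{-\alpha k}M .
\]
A given $\delta_i$ occurs in $d_j$ only if $|j-k|\ge|i-k|$, and \eqref{eps} follows. Finally, $\sum_j\delta_j\le b_0\le CM$ by Lemma \ref{L:growth}.
\end{proof}

\subsection{The third step: the remainder and its bound}

\begin{proposition}\label{P:h}
Let $w$ be $n$-superharmonic in $\Omega$ and let $x\in\Omega^R$. There is a unique real number $h_R(x)$ such that
\begin{equation}\label{defh}
\lim_{r\to0}\fint_{B(x,r)\setminus B(x,r/e)}\Big|w(y)-\int_{|y-x|}^Ra(x,s)\frac{ds}s-h_R(x)\Big|\,dy=0 .
\end{equation}
It satisfies \eqref{riesz}, \eqref{hbound} and
\begin{equation}\label{change}
h_{R'}(x)-h_R(x)=\int_{R'}^Ra(x,s)\frac{ds}s\quad\text{for }0<R'<R.
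\end{equation}
If $x\in\Omega^{8R}$, then for every $\ell\in\R$
\begin{equation}\label{osc}
|h_R(x)-\ell|\le C\fint_{B(x,8R)}|w-\ell|\,dy .
\end{equation}
\end{proposition}

\begin{proof}
Uniqueness is clear. If \eqref{defh} holds for one radius, then it holds for every admissible radius, with \eqref{change}. Adding a constant to $w$ adds it to $h_R$. So, to prove existence, \eqref{riesz} and \eqref{hbound}, we may assume that $w\ge0$ in $B(x,4R)\subset\Omega$.

On the cylinder put $p(t)=\int_0^tb$, which is the integral appearing in \eqref{defh}, and let $J_k=\int_{Q_k}(w-p)\,dv$. Since $\varepsilon_k=\int_{Q_k}|D(w-p)|\,dv$, integration in $t$ and the Poincar\'e inequality give
\begin{equation}\label{J}
|J_{k+1}-J_k|\le\varepsilon_k+\varepsilon_{k+1},\qquad\int_{Q_k}|w-p-J_k|\,dv\le C\varepsilon_k .
\end{equation}
By Proposition \ref{P:sum}, $J_k$ converges to a number $h_R(x)$ with $|h_R(x)-J_0|\le CM$. Each annulus in \eqref{defh} is covered by two consecutive $Q_k$, so \eqref{defh} holds. Lemmas \ref{L:facts}(2) and \ref{L:growth} give $|J_0|\le CM$, which proves \eqref{hbound}.

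Clearly $\int_{Q_k}p\,dv\to\W(x,R)\in[0,\infty]$. So \eqref{riesz} follows once we know that $\int_{Q_k}w\,dv\to w(x)$. By lower semicontinuity, $i(r)=\inf_{B(x,r)}w$ tends to $w(x)$ as $r\to0$. This settles the case $w(x)=\infty$. If $w(x)<\infty$, Lemma \ref{L:facts}(2) gives
\[
0\le\fint_{B(x,r)}(w-i(2r))\,dy\le C\big(i(r)-i(2r)\big)\to0,
\]
which settles the other case.

To prove \eqref{osc}, let $w$ have any sign and let $T$ be the average on the right of \eqref{osc}. By Lemma \ref{L:facts}(3),
\[
\ell-CT\le i(4R)\le i(R)\le\ell+8^nT.
\]
Applying \eqref{hbound} to $w-i(4R)$ gives $|h_R(x)-i(4R)|\le CT$, and \eqref{osc} follows.
\end{proof}

\subsection{The last step: continuity of the remainder}

Estimate \eqref{osc} turns convergence in the mean into pointwise convergence. We state this in a form that also applies at infinity.

\begin{lemma}\label{L:point}
Let $w$ be $n$-superharmonic, with finite Riesz mass, in a punctured neighborhood of $0$. Let $U(r)$ be a Lipschitz function of $\log r$ such that
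\[
\fint_{r/e\le|y|<r}|w(y)-U(|y|)|\,dy\to0\quad\text{as }r\to0 .
\]
Then $h_{|x|/2}(x)-U(|x|)\to0$ as $x\to0$. The same holds with $\infty$ in place of $0$ as the limit point.
\end{lemma}

\begin{proof}
Let $K$ be the Lipschitz constant and fix $\tau\in(0,\frac1{16})$. By \eqref{osc} with $R=\tau|x|$ and $\ell=U(|x|)$,
\[
|h_{\tau|x|}(x)-U(|x|)|\le CK\tau+C\tau^{-n}\fint_{|x|/e\le|y|<e|x|}|w(y)-U(|y|)|\,dy=CK\tau+o(1).
\]
Since the mass is finite, $a(x,\frac12|x|)\to0$. So $h_{\tau|x|}(x)-h_{|x|/2}(x)\to0$ by \eqref{change}. Thus $\limsup|h_{|x|/2}(x)-U(|x|)|\le CK\tau$, and $\tau$ is arbitrary.
\end{proof}

\begin{proof}[The proof of Theorem \ref{T2}]
Only the continuity of $h_R$ remains. For $0<R'<R$ the right side of \eqref{change} is continuous in $x\in\Omega^R$. This follows from dominated convergence, because at most countably many spheres with a given center carry mass. After a translation and a dilation, it is therefore enough to prove that $h_1$ is continuous at $0$ when $w$ is $n$-superharmonic in $B(0,2)$.

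Let $V$ be as in Theorem \ref{T1}. By \eqref{defh} at the origin, Lemma \ref{L:point} applies with $U=V+h_1(0)$. Hence
\begin{equation}\label{key}
h_{|x|/2}(x)=V(|x|)+h_1(0)+o(1).
\end{equation}
Write $r=|x|$. By \eqref{change} and \eqref{key}, it remains to show that
\begin{equation}\label{recentre}
\int_{r/2}^1a(x,s)\frac{ds}s-\int_r^1a(0,s)\frac{ds}s\to0\quad\text{as }x\to0.
\end{equation}
Fix $K\ge2$. For $s\le r$ we have $B(x,s)\subset B(0,2r)\setminus\{0\}$, so the interval $(r/2,r)$ contributes $o(1)$. For $r<s<Kr$, both $a(x,s)$ and $a(0,s)$ lie between $m=(\mu(\{0\})/\sigma)^{1/(n-1)}$ and $a(0,(K+1)r)=m+o(1)$. So this interval also contributes $o(1)$. For $Kr\le s\le1$, both lie between $a(0,(1-\frac1K)s)$ and $a(0,(1+\frac1K)s)$. By a change of variables,
\[
\int_{Kr}^1\Big[a\big(0,(1+\tfrac1K)s\big)-a\big(0,(1-\tfrac1K)s\big)\Big]\frac{ds}s\le a\big(0,\tfrac32\big)\log\frac{K+1}{K-1}.
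\]
Letting $x\to0$ and then $K\to\infty$ proves \eqref{recentre}.
\end{proof}

\begin{remark}\label{R:p}
Let $1<p<n$ and $p\ne2$. Consider $u=\log\frac1{|x|}+\epsilon\theta_1$, where $\theta=x/|x|$, and put $q=(1+\epsilon^2|\nabla_\theta\theta_1|^2)^{(p-2)/2}$. For small $\epsilon$,
\[
\mu=-\Delta_pu=|x|^{-p}\big((n-p)q-\epsilon\operatorname{div}_\theta(q\nabla_\theta\theta_1)\big)\ge0,\qquad\mu(B(0,s))=s^{n-p}\int_{\Sp}q .
\]
It follows that, as $x\to0$,
\[
W^\mu_{1,p}(x,1)=\int_0^1\Big(\frac{\mu(B(x,s))}{s^{n-p}}\Big)^{\frac1{p-1}}\frac{ds}s=\Big(\int_{\Sp}q\Big)^{\frac1{p-1}}\log\frac1{|x|}+O(1).
\]
The limit of $u/W^\mu_{1,p}$ therefore depends on $\epsilon$. So there is no constant $c(n,p)$ for which $u-c(n,p)W^\mu_{1,p}$ is locally bounded for all $p$-superharmonic $u$.
\end{remark}

\section{The Arsove--Huber theorem with exact profile}\label{S4}

\subsection{The expansion at a point}

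\begin{proof}[The proof of Theorem \ref{T1}]
By \eqref{riesz}, $w(x)=\W(x,\frac12|x|)+h_{|x|/2}(x)$. So \eqref{key} gives \eqref{expansion} with $c=h_1(0)$. The gradient integral is finite near $0$ because $\sum\varepsilon_k<\infty$ in Proposition \ref{P:sum}, and away from $0$ because $w\in W^{1,1}_{loc}$.

Next let $q\in[0,1]$. We construct a set $E_q$ satisfying \eqref{thin} such that
\begin{equation}\label{local}
\W\big(x,\tfrac12|x|\big)=o\Big(\big(\log\tfrac1{|x|}\big)^q\Big)\quad\text{as }x\to0,\ x\notin E_q .
\end{equation}
The construction is that of \cite[Section 3.4]{MQ}. Since $\sum_{i\ge1}\mu(\Omega_i)<\infty$, there are positive numbers $\tau_i\to0$ with $\sum\tau_i^{1-n}\mu(\Omega_i)<\infty$. Let $u_i$ be given by Lemma \ref{L:KM} on $\Omega_i$. Let $E_q$ consist of the points $x\in\bigcup_{i\ge1}\omega_i$ such that $u_i(x)>\tau_ii^q$ for every $i$ with $x\in\omega_i$. Then
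\[
i^{q(n-1)}\capn(E_q\cap\omega_i,\Omega_i)\le\tau_i^{1-n}\mu(\Omega_i),
\]
so \eqref{thin} holds. If $x\notin E_q$ is small and nonzero, there is $i$ with $x\in\omega_i$ and $u_i(x)\le\tau_ii^q$. Since $B(x,\frac12|x|)\subset\Omega_i$,
\[
\W\big(x,\tfrac12|x|\big)\le\W\big(x,\tfrac16|x|\big)+C\mu(\Omega_i)^{\frac1{n-1}}\le C\tau_ii^q+C\mu(\Omega_i)^{\frac1{n-1}} .
\]
This proves \eqref{local}. The cases $q=0$ and $q=1$ give the first two items of the theorem.

Finally, $\W\ge0$ and \eqref{expansion} give $\underline w(r)\ge V(r)+c-o(1)$. A sphere $\{|x|=r\}\subset\omega_i$ has capacity in $\Omega_i$ bounded below by a positive dimensional constant. So for small $r$ it is not contained in $E_0$, and the reverse inequality follows from the first item.
\end{proof}

\begin{proof}[The proof of Corollary \ref{C1}]
Let $\mu'$ be the restriction of $\mu$ to $B(0,1)\setminus\{0\}$. We have
\[
V(r)-m\log\frac1r=\int_r^1\big(a(0,s)-m\big)\frac{ds}s ,
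\]
and, since $m>0$,
\[
0\le a(0,s)-m=(1+o(1))\frac{\mu'(B(0,s))}{(n-1)\sigma m^{n-2}}\quad\text{as }s\to0 .
\]
By Fubini's theorem, $\int_r^1\mu'(B(0,s))\frac{ds}s=\int\log\frac1{\max\{r,|y|\}}\,d\mu'(y)$. So $V(r)-m\log\frac1r$ increases as $r$ decreases, and its limit is finite exactly when \eqref{moment} holds. All the assertions now follow from Theorem \ref{T1} and $\W\ge0$.
\end{proof}

\subsection{The expansion at infinity}

A nonconstant entire $n$-superharmonic function is unbounded below, so its behavior at infinity cannot be read off from Theorem \ref{T1} by composing with an inversion. We use Proposition \ref{P:sum} directly.

\begin{theorem}\label{T4}
Let $w$ be $n$-superharmonic in $\R^n$, with $\mu(\R^n)<\infty$ and $w(x)\ge-K\log(2+|x|)$ for some $K$. There is $c\in\R$ such that
\[
w(x)=c-\int_1^{|x|}a(0,s)\frac{ds}s+\W\big(x,\tfrac12|x|\big)+o(1)\quad\text{as }x\to\infty .
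\]
\end{theorem}

\begin{proof}
Use the notation of Section \ref{Sub:cyl} with center $0$ and $R=1$, now for all $t\in\R$ and $k\in\mathbb Z$. For a positive integer $l$, apply Proposition \ref{P:sum} with radius $e^l$ to $w-\inf_{B(0,4e^l)}w$. The corresponding infimum $M_l$ is $O(l)$ by the lower bound on $w$. After shifting indices, \eqref{eps} reads
\[
\varepsilon_k\le C\sum_{j\ge-l}e^{-\alpha|j-k|}\delta_j+Ce^{-\alpha(k+l)}M_l\quad\text{for }k\ge-l .
\]
Let $l\to\infty$ and then sum over $k$. This gives
\[
\sum_{k\in\mathbb Z}\varepsilon_k\le C\sum_{j\in\mathbb Z}\delta_j\le C\mu(\R^n)^{\frac1{n-1}}.
\]
By \eqref{J}, $J_k$ has a finite limit $c$ as $k\to-\infty$, and $U(r)=c-\int_1^ra(0,s)\frac{ds}s$ satisfies the hypothesis of Lemma \ref{L:point} at infinity. That lemma and \eqref{riesz} finish the proof.
\end{proof}

\section{Conformally flat manifolds with nonnegative Ricci curvature}\label{S5}

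Besides \eqref{MQg}, we use the Brezis--Merle type inequality of \cite[Proposition 4.1]{MQ} in the following form. There are positive dimensional constants $c_n$ and $C$ with this property: if $\mu\ne0$ is given by a nonnegative integrable density on a bounded domain $G$ of diameter $d$, then
\begin{equation}\label{BM}
\int_G\exp\Big(\frac{c_n\W(x,d)}{\mu(G)^{1/(n-1)}}\Big)dx\le Cd^n .
\end{equation}

\begin{proof}[The proof of Theorem \ref{T3}]
By \eqref{MQg}, Theorem \ref{T4} applies to $\phi$. This gives the first formula in \eqref{geo}.

Put $\ell(r)=\int_1^re^{U(s)}ds$. Since $0\le a(0,s)\le m\le1$, the function $e^{U(r)}$ is nonincreasing and $re^{U(r)}$ is nondecreasing. Hence $\ell(r)\to\infty$, and for $r\ge2$ we have $re^{U(r)}\le2\ell(r)$ and $\ell(2r)\le3\ell(r)$. Every path from $0$ to $x$ crosses all smaller spheres about $0$, and $\phi(y)\ge U(|y|)-o(1)$. Therefore
\begin{equation}\label{dlow}
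d_g(0,x)\ge(1-o(1))\,\ell(|x|).
\end{equation}

For the upper bound, let $A_r=\{r/2<|x|<2r\}$ and $G_r=\{r/4<|x|<4r\}$. If $x\in A_r$, then $B(x,\frac12|x|)\subset G_r$. Also $\mu(G_r)\to0$ as $r\to\infty$. Applying \eqref{BM} to the restriction of $\mu$ to $G_r$, we find positive numbers $\eta_r\to0$ with
\[
\fint_{A_r}\exp\big(\eta_r^{-1}\W(x,\tfrac12|x|)\big)\,dx\le C.
\]
For $s\ge0$, $q\ge1$ and $q\eta_r\le1$, convexity gives $(e^s-1)^q\le e^{qs}-1\le q\eta_re^{s/\eta_r}$. Combining this with the expansion of $\phi$, we get
\begin{equation}\label{Lq}
\fint_{A_r}\big|e^{\phi(x)-U(|x|)}-1\big|^qdx\to0\quad\text{for every }q\in[1,\infty).
\end{equation}
Let $F_r(\theta)=d_g(0,r\theta)/\ell(r)$ for $\theta\in\Sp$. We bound the distance by the length of the ray and use \eqref{Lq} with $q=1$ on dyadic annuli. This gives
\begin{equation}\label{dmean}
\fint_{\Sp}F_r\,d\theta\le\frac1{\ell(r)}\int_0^r\fint_{\Sp}e^{\phi(s\theta)}d\theta\,ds=1+o(1).
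\end{equation}
The Euclidean gradient of $d_g(0,\cdot)$ is bounded by $e^\phi$. So Morrey's inequality on $A_r$ and \eqref{Lq} with $q=2n$ give, for large $r$,
\[
|F_r(\theta)-F_r(\theta')|\le C\frac{re^{U(r)}}{\ell(r)}|\theta-\theta'|^{1/2}\le C|\theta-\theta'|^{1/2}.
\]
By \eqref{dlow} and \eqref{dmean}, $F_r\to1$ in $L^1(\Sp)$. By equicontinuity the convergence is uniform. This is the second formula in \eqref{geo}.

Next, the function
\[
r^me^{U(r)}=\exp\Big(c+\int_1^r\big(m-a(0,s)\big)\frac{ds}s\Big)
\]
is nondecreasing and has a limit $\kappa\in(0,\infty]$. Hence $\ell(r)/r^{1-m}\to\kappa/(1-m)$ if $m<1$, and $\ell(r)/\log r\to\kappa$ if $m=1$. Since $0\le a(0,s)\le m$,
\[
m^{n-2}\big(m-a(0,s)\big)\le\frac{\mu(\R^n\setminus B(0,s))}\sigma\le(n-1)m^{n-2}\big(m-a(0,s)\big).
\]
As $m>0$, Fubini's theorem and \eqref{ricci} show that $\kappa<\infty$ if and only if \eqref{geomoment} holds.

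It remains to give examples. Let $a(s)$ be a smooth nondecreasing function that vanishes near $0$ and tends to $m\in(0,1]$ at infinity, and set $\phi(x)=-\int_0^{|x|}a(s)\frac{ds}s$. Then $a(0,s)=a(s)$, and $g$ is complete because $a\le1$. In terms of the distance $\varrho$ from the origin, $g=d\varrho^2+f^2g_{\Sp}$ with $f=|x|e^\phi$. The derivative $df/d\varrho=1-a$ is nonincreasing and takes values in $[0,1]$, so $g$ has nonnegative sectional curvature. If $m-a(s)=1/s$ for large $s$, then $\kappa<\infty$. If $m-a(s)=1/\log s$ for large $s$, then $\kappa=\infty$.
\end{proof}

\end{document}
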